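\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}

\title{Energy and internal length scale of the cross-tie wall in a nonlocal model from micromagnetics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cross-tie wall is a periodic ensemble of N\'eel walls and vortices observed in soft ferromagnetic films. We study it in the two-dimensional thin-film model with nonlocal stray field energy, minimising over all magnetisations with one vortex and one antivortex per period. No symmetry and no wall geometry are prescribed. We prove that the pattern of Alouges, Rivi\`ere, and Serfaty is asymptotically the unique optimum and that it costs $1-\pi/4$ times as much as a $180^\circ$ N\'eel wall. We also expand the minimal energy up to the order of the renormalised energy. This determines the internal length scale of the wall, including the constant: for exchange parameter $\eps$ and anisotropy $q$, the optimal period is asymptotic to $\frac{2\pi(4-\pi)}{2+\pi}\,q^{-1}(\log \eps q)^{-2}$.
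\end{abstract}

\section{Introduction}

In a soft ferromagnetic film, two domains of opposite magnetisation are often separated by a cross-tie wall. Vortices and antivortices alternate along such a wall, and a second N\'eel wall, called a tie, crosses it at every antivortex. Our aim is to derive this pattern, and the distance between neighbouring ties, from the energy. The distance is invisible at leading order. It is selected at the order of the renormalised energy, which Ignat and Moser \cite{IM} computed for one-dimensional configurations of N\'eel walls. We therefore need an expansion of the same precision in two dimensions, for walls whose shape is unknown.

\subsection{The model}

\paragraph{The magnetisation}
A wall of period $w$ along the $x_2$-axis is described on the cylinder $\Sigma_w=\R\times(\R/w\Z)$. For $\eps>0$, let $\mathcal M_{\eps,w}$ be the set of all $m=(m',m_3)\in H^1_\loc(\Sigma_w;\Ss^2)$ with two properties:
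\begin{itemize}
\item $m\mp e_2\in H^1(\{\pm x_1>0\})$;
\item $m_3=0$ outside of two disjoint closed discs of radius $\eps$, and $m'$ has degree $+1$ around one of them and $-1$ around the other.
\end{itemize}
The discs are the cores of the vortex and the antivortex. Their positions are free.

\paragraph{The energy}
For $q>0$, we consider the sum of exchange, anisotropy, and stray field energy
\[
E_{\eps,q}(m)=\frac\eps2\int_{\Sigma_w}|\nabla m|^2\,dx+\frac q2\int_{\Sigma_w}m_1^2\,dx+\frac12\int_{\Sigma_w}\bigl||\nabla|^{-1/2}\div m'\bigr|^2dx .
\]
This is the two-dimensional version of the functionals in \cite{IM,IM2}. One may add a fixed multiple of $\eps^{-1}\int m_3^2\,dx$ without affecting any of the results. The least energy per unit length is
\[
\sigma(w)=\frac1w\inf_{\mathcal M_{\eps,w}}E_{\eps,q}.
\]
It depends only on $\eps q$ and $qw$.

\paragraph{The cross-tie pattern}
For $w=2$ and $|x_2|\le1$, write $y=1-|x_2|$ and define
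\[
\psi_*(x)=\begin{cases}\sqrt{x_1^2+y^2}&\text{if }|x_1|\ge y,\\ (|x_1|+y)/\sqrt2&\text{if }|x_1|\le y,\end{cases}
\qquad m_*=(-\partial_2\psi_*,\partial_1\psi_*,0).
\]
This field has a vortex at $(0,\pm1)$ and an antivortex at $0$. It jumps across the main wall $\{x_1=0\}$ and across the tie $\{x_2=0\}$.

\begin{question}
As $\eps q\searrow0$, which magnetisations and which periods minimise the energy per unit length?
\end{question}

\subsection{Motivation}

DeSimone, Kohn, M\"uller, and Otto \cite{DKMO} proposed that the period results from a competition between the repulsion of N\'eel walls and the anisotropy. Their argument for the cross-tie wall is heuristic and rests on an analogy with one-dimensional walls. Ignat and Moser \cite[Section 1.2]{IM} name this length scale as one of the reasons for studying the renormalised energy. There are also calculations based on an ansatz \cite{Met}, simulations \cite{Don}, and measurements \cite{HS,Wie}. We know of no earlier rigorous result on the period.

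\subsection{Main results}

As in \cite{IM}, we use the core width $\delta=\eps\log\frac1\eps$, and we set $\Lambda=\log\frac1\delta$. The first result concerns a fixed period.

\begin{theorem}\label{thm:energy}
There exists $\mathbb W\in\R$ with the following properties. Let $\eps\searrow0$, and let $q=q(\eps)>0$ satisfy $\log\frac1q\le o(\Lambda)$.
\begin{enumerate}
\item[(i)] Suppose that $m_\eps\in\mathcal M_{\eps,2}$ and $\limsup\Lambda E_{\eps,q}(m_\eps)\le\frac{\pi(4-\pi)}4$. Then, after translations, $m_\eps\to m_*$ in $L^2_\loc$, and
\begin{equation}\label{eq:main}
E_{\eps,q}(m_\eps)\ge\frac{\pi(4-\pi)}{4\Lambda}+\frac{\mathbb W+o(1)}{\Lambda^2}+\left(\frac{2+\pi}4+o(1)\right)q .
\end{equation}
\item[(ii)] There exist $m_\eps\in\mathcal M_{\eps,2}$ for which the reverse inequality holds.
\end{enumerate}
\end{theorem}

The second result gives the internal length scale. Let
\[
\Lambda_0=\log\frac1{\eps q}\qquad\text{and}\qquad w_*=\frac{2\pi(4-\pi)}{2+\pi}\,\frac1{q\Lambda_0^2}.
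\]

\begin{theorem}\label{thm:period}
As $\eps q\searrow0$,
\begin{equation}\label{eq:period}
\Lambda_0^2\bigl(\sigma(zw_*)-\sigma(w_*)\bigr)\to\frac{\pi(4-\pi)}8\,(z-1-\log z)
\end{equation}
locally uniformly in $z>0$. Furthermore, there exists $\beta>0$ such that, for the range of periods $I=\{w:(\eps q)^\beta\le qw\le(\eps q)^{-\beta}\}$, the following holds. If $w\in I$ and $m\in\mathcal M_{\eps,w}$ satisfy
\[
\frac1wE_{\eps,q}(m)\le\inf_I\sigma+o(\Lambda_0^{-2}),
\]
then $w/w_*\to1$. Moreover, $m$ converges to $m_*$ in $L^2_\loc$ after translation and rescaling to period $2$.
\end{theorem}

The three terms in \eqref{eq:main} have the following meaning.
\begin{description}
\item[Tail energy.] A N\'eel wall of angle $2\theta$ costs $\frac\pi{2\Lambda}(1-\cos\theta)^2$ per unit length. The first term is the integral of this density over the walls of $m_*$. It is $1-\frac\pi4\approx0.21$ times the energy of a straight $180^\circ$ wall. A longer period leaves more room for the tails and lowers this energy. This gives the term $-\log z$ in \eqref{eq:period}.
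\item[Renormalised energy.] The number $\mathbb W$, defined in \eqref{eq:W}, collects the core energies and the interaction between the walls.
\item[Anisotropy energy.] The last term is $\frac q2\int m_{*1}^2\,dx$. It favours short periods and gives the term $z$ in \eqref{eq:period}.
\end{description}

\subsection{Physical relevance}

For a film of thickness $t$, exchange length $d$, and quality factor $Q$, we have $\eps=2d^2/t$ and $q=2Q/t$. The optimal period is then
\[
w_*\sim\frac{\pi(4-\pi)}{2+\pi}\,\frac{t}{Q\,\bigl(\log (t^2/Qd^2)\bigr)^2}.
\]
The model describes thin films, so this formula is not meant for the thicker samples of \cite{Wie}. Also, the theorems concern walls with one pair of vortices per period and periods in $I$. We make no claim about patterns with further vortices.

\subsection{Comparison with earlier work}

The pattern $m_*$ is due to Alouges, Rivi\`ere, and Serfaty \cite{ARS}. They proved its optimality by means of entropies, in a different model where the wall energy is proportional to $\sin\theta-\theta\cos\theta$. For the present energy, DeSimone, Kn\"upfer, and Otto \cite{DKO} and Ignat and Otto \cite{IO} proved that straight walls are optimal at leading order in the absence of vortices. Ignat and Otto \cite{IO2} also obtained compactness in the presence of a vortex. The second-order expansions of \cite{IM,IM2} are one-dimensional.

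From \cite{DKO,IO} we take the idea of testing the stray field with a function that jumps along an orbit of $m'^\perp$. The expansion in $1/\Lambda$ and the comparison with a limiting stray field potential follow \cite{IM}. We add three ingredients. The separatrices of the antivortex serve as walls. A backflow from the ties to the vortex calibrates the pattern, whatever the shape of the separatrices. An estimate on parallel curves gives the sharp core energy without any bound on the curvature.

\subsection{Notation}

Except in Section \ref{sec:period}, we take $w=2$, write $\Sigma=\Sigma_2$, and use the fundamental domain $\Omega=\R\times(-1,1)$. We work with $n=(m_2,-m_1)$, so that $\curl n=-\div m'$ and $n\to\pm e_1$ as $x_1\to\pm\infty$. We set
\[
\ell=\eps\Lambda,\qquad\kappa=\Lambda^{-4},\qquad c_0=2-\tfrac\pi2,\qquad f(\gamma)=2\gamma-\gamma^2 .
\]
Note that $\log\frac1\ell=\Lambda+o(1)$. The letters $c,C$ denote positive constants, and $P$ denotes any quantity bounded by a fixed power of $\Lambda$.

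Let $\nabla^\perp=(-\partial_2,\partial_1)$. For an oriented curve $\Gamma$ with unit tangent $\tau$ and normal $\nu$, we write $|\Gamma|$ for its length and $[\Gamma]$ for the vector measure $\tau\,dl$. The $L^p$-norm is $\|\cdot\|_p$, and the homogeneous $H^{\pm1/2}$-seminorms are $|\cdot|_{\pm1/2}$. With $D_hu=u(\cdot+h)-u$, we have
\begin{equation}\label{eq:norm}
|u|_{1/2}^2=\frac1{4\pi}\int_{\R^2}\|D_hu\|_2^2\,\frac{dh}{|h|^3},\qquad
\frac1{4\pi}\int_{r_1<|h|<r_2}4|h\cdot\nu|\,\frac{dh}{|h|^3}=\frac4\pi\log\frac{r_2}{r_1}.
\end{equation}

\section{The renormalised energy}

\subsection{The limiting stray field potential}

Let
\[
R(s)=\sqrt{1+s^2},\qquad\gamma(s)=1-\max\{s/R(s),1/\sqrt2\},\qquad\gamma_0=\gamma(0),
\]
and let $\omega$ be the measure $-\gamma'\,ds=R^{-3}ds$ on $(1,\infty)$. Then $f(\gamma_0)=\frac12$, and $f(\gamma)=R^{-2}$ on $(1,\infty)$.

The jump set $\Gamma_*$ of $n_*=\nabla\psi_*$ consists of four arms that meet at $0$. We orient the two vertical arms towards $0$ and the two horizontal arms away from $0$. With $g_*=\gamma(|x_1|)$, we have $n_*\cdot\tau=1-g_*$ on $\Gamma_*$. Elementary integration gives
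\begin{equation}\label{eq:numbers}
\begin{gathered}
\int_{\Gamma_*}g_*\,dl=2,\qquad\int_{\Gamma_*}g_*^2\,dl=c_0,\qquad\int_\Sigma n_{*2}^2\,dx=1+\frac\pi2,\\
\int R\,d\omega=\frac\pi4,\qquad\int\frac{d\omega}R=\frac\pi8-\frac14 .
\end{gathered}
\end{equation}

Up to a factor, the limiting stray field potential on the film is
\[
Z_*=\zeta_*\,(1-|n_{*1}|),\qquad\zeta_*=-\sgn(x_1x_2).
\]
It satisfies
\begin{equation}\label{eq:Zstar}
\nabla^\perp Z_*=2g_*[\Gamma_*]-2b_*,\qquad b_*=|b_*|\,n_*,\qquad\int_\Sigma|b_*|\,dx=\frac\pi2 .
\end{equation}
Here $b_*$ is the superposition of the four segments from $(0,\pm1)$ to $(\pm s,0)$, each with weight $\frac12d\omega(s)$.

\subsection{The energy of the limiting stray field}

Set $\Theta(h)=4\int_{\Gamma_*}g_*^2|h\cdot\nu|\,dl$. If $Z-Z_*\in W^{1,3/2}(\Sigma)$, then
\begin{equation}\label{eq:Theta}
\|D_hZ\|_2^2=\Theta(h)+O(|h|^{4/3})\quad\text{for }|h|\le1 .
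\end{equation}
For such $Z$, we can therefore define
\[
\mathcal R(Z)=\frac1{4\pi}\int_{\R^2}\Bigl(\|D_hZ\|_2^2-1_{|h|<1}\Theta(h)\Bigr)\frac{dh}{|h|^3}.
\]

A \emph{profile} is a smooth odd function $G:\R\to\R$ that equals $1$ near $+\infty$ and satisfies the Hardy inequality
\begin{equation}\label{eq:hardy}
\frac\pi2\int_0^\infty G'y^2\,dt\le\int_0^\infty(y')^2\,dt\quad\text{whenever }y(0)=0 .
\end{equation}
Any smooth odd function equal to $1$ near $+\infty$ becomes a profile when it is compressed enough. Let
\[
B(h)=\int_{\Gamma_*}g_*^2\int_\R|G(g_*(t+h\cdot\nu))-G(g_*t)|^2\,dt\,dl .
\]
Then $B(h)\le C|h|^2$ and $B(h)=\Theta(h)+O(1)$. We define
\begin{equation}\label{eq:W}
\begin{gathered}
\mathcal C(G)=\frac1{4\pi}\int_{\R^2}\Bigl(B(h)-1_{|h|>1}\Theta(h)\Bigr)\frac{dh}{|h|^3},\\
\mathbb W=-\frac{\pi^2}8\Bigl(\mathcal R(Z_*)+\inf_G\mathcal C(G)\Bigr).
\end{gathered}
\end{equation}
The proof of Theorem \ref{thm:energy} will show that the infimum is finite.

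\section{The core}

\subsection{The profile near the core}

In the upper bound, an even function $V$ will describe the magnetisation across a wall. The following quantity measures how far $V$ and a profile $G$ are from being dual to each other:
\[
\mathcal D(V,G)=\int_\R\Bigl(\bigl((\sqrt V)'\bigr)^2-\frac\pi2G'V\Bigr)dt+\frac12\Bigl|V'-\frac\pi2|\partial_t|G\Bigr|_{-1/2}^2 .
\]
If $V(0)=0$, then both terms are nonnegative. Let $V_0(t)=\frac12\log(1+t^2)$.

\begin{lemma}\label{lem:profile}
For every $\theta>0$ there exist a profile $G$ and an even function $V\ge0$ such that $V(0)=0$, $\sqrt V$ is Lipschitz, $V-V_0$ is constant for large $|t|$, and $\mathcal D(V,G)\le\theta$.
\end{lemma}

\begin{proof}
Fix a profile $G_0$ that satisfies \eqref{eq:hardy} with an extra factor $\frac12$ on the right. Since $V_0'-\frac\pi2|\partial_t|G_0=O(|t|^{-3})$ is odd, $\mathcal D(V_0,G_0)$ is finite. Let $\mathcal V$ be the convex set of even functions $V\ge0$ with $V(0)=0$ and $(\sqrt V)'\in L^2$, equipped with locally uniform convergence. For odd $\xi\in C_0^\infty(\R)$, set
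\begin{align*}
Q(\xi)&=\frac{\pi^2}4\int\xi\,|\partial_t|G_0\,dt+\frac{\pi^2}8|\xi|_{1/2}^2,\\
\mathcal L(V,\xi)&=\int\Bigl(\bigl((\sqrt V)'\bigr)^2-\frac\pi2(G_0+\xi)'V\Bigr)dt-Q(\xi).
\end{align*}
Expanding the square gives
\[
\mathcal D(V,G_0+\xi)=\mathcal D(V,G_0)+Q(\xi),\qquad\sup_\xi\mathcal L(V,\xi)=\mathcal D(V,G_0).
\]
By homogeneity, $\inf_V\mathcal L(V,\xi)$ equals $-Q(\xi)$ if $G_0+\xi$ is a profile, and $-\infty$ otherwise.

The function $\mathcal L$ is convex and lower semicontinuous in $V$ and concave in $\xi$, and $\mathcal L(\cdot,0)$ has compact sublevel sets. Under these hypotheses, the minimax theorem \cite[Chapter 6]{AE} gives $\inf\sup\mathcal L=\sup\inf\mathcal L$. Hence there exist $V\in\mathcal V$ and a profile $G$ with $\mathcal D(V,G)<\theta$.

It remains to modify $V$. After taking a convex combination with $V_0$, we may assume that $V\ge\lambda V_0$ for some $\lambda>0$. Let $c_k$ be the mean of $W=V-V_0\in\dot H^{1/2}$ over $[k,2k]$. Let $\chi_k$ be an even cut-off function that equals $1$ on $[0,k]$ and vanishes beyond $2k$, with $|\chi_k'|\le C/k$. Set $V_k=\chi_kV+(1-\chi_k)(V_0+c_k)$. The Poincar\'e inequality on half-annuli, applied to the harmonic extension of $W$, shows that
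\[
|V_k-V|_{1/2}\to0\qquad\text{and}\qquad\frac1k\int_k^{2k}(W-c_k)^2\,dt\to0 .
\]
For large $k$ we have $V_k\ge\chi_kV$ and $V_k\ge\frac\lambda2V_0$. Thus $\int_k^\infty(V_k')^2/V_k\,dt\to0$, and $\mathcal D(V_k,G)\to\mathcal D(V,G)$. Finally, we approximate $\sqrt{V_k}$ in $H^1(-2k,2k)$ by piecewise linear interpolation.
\end{proof}

\subsection{A potential for the magnetisation}

From here to the end of Section \ref{sect:lower}, we consider a sequence as in Theorem \ref{thm:energy}(i) and a fixed profile $G$. Constants may depend on $G$. The energy of $m$ is at least
\[
E=\frac\eps2\|\nabla n\|_2^2+\frac q2\|n_2\|_2^2+\frac12|\curl n|_{-1/2}^2,
\]
and this expression is continuous in $H^1$. We mollify $n$, cut it off at the ends, and project it onto $\Ss^1$ outside of two slightly larger disjoint discs. The projection is possible because $H^1\subset\mathrm{VMO}$. We may therefore assume that $n$ is smooth, $|n|\le1$, $|n|=1$ outside of the discs, and $n=\pm e_1$ for large $\pm x_1$. By hypothesis,
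\begin{equation}\label{eq:budget}
\limsup\frac{2\Lambda}\pi E\le c_0<0.43 .
\end{equation}
In particular, $\ell\|\nabla n\|_2^2\le C$.

Write $n=\nabla\psi+v$, where $\psi$ is a single-valued function on $\Sigma$, and $v$ is divergence free and decays at infinity. The mean of $v$ over $x_2$ is the mean of $(0,n_2)$. Hence
\[
|v|_{1/2}=|\curl n|_{-1/2}\qquad\text{and}\qquad\|v\|_2^2\le\|n_2\|_2^2+|v|_{1/2}^2 .
\]
Let $\hat q=\Lambda^{-2}\min\{q,1\}$ and $\|J\|_*=\|(|\nabla|+\hat q)^{-1/2}J\|_2$. Then $\log\frac1{\hat q}=o(\Lambda)$ and $\hat q\|v\|_2^2\le C\Lambda^{-3}$. By Young's inequality, every vector field $J$ satisfies
\begin{equation}\label{eq:dual}
\frac{2\Lambda}\pi\Bigl(E-\frac q2\|n_2\|_2^2\Bigr)\ge\frac\ell\pi\|\nabla n\|_2^2+\int_\Sigma J\cdot v\,dx-\frac\pi{4\Lambda}\|J\|_*^2-\frac C{\Lambda^2}.
\end{equation}
On any section of $\Sigma$ of bounded length, $\|v\|_4^2\le C\log\frac1{\hat q}\,(|v|_{1/2}^2+\hat q\|v\|_2^2)\to0$. As $|n|\le1$, Morrey's embedding and compactness imply that
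\begin{equation}\label{eq:lip}
|\psi(x)-\psi(x')|\le\dist_\Sigma(x,x')+o(1),
\end{equation}
uniformly for pairs at bounded distance.

\subsection{An estimate on parallel curves}

We consider the following situation.
\begin{itemize}
\item We have Lipschitz functions $0\le\phi\le g\le1$ on $\Sigma$, where $g=g(x_1)$ and $|g'|\le Cg$. The Lipschitz constant of $\phi$, the diameter of $\supp\phi$, and the values of $1/g$ on $\supp\phi$ are at most $P$.
\item The $\frac\kappa4$-neighbourhood $U$ of $\supp\phi$ does not meet the two discs.
\item The set $\Gamma$ is a union of at most four oriented rectifiable arcs, and $\zeta:U\to\{\pm1\}$ satisfies $\nabla^\perp\zeta=2[\Gamma]$ in $U$.
\item We have $\tau=n$ on $\Gamma\cap U$, except on a set $\Gamma'$ of bounded length.
\end{itemize}
Let $d=\dist(\cdot,\Gamma)$. The next lemma shows that the exchange energy pays for smoothing out the jump of $\phi\zeta$.

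\begin{lemma}\label{lem:core}
Let $Y=\phi\,\zeta\,G(gd/\ell)$, $L=\int_\Gamma\phi\,dl$, and $e=\int_{\Gamma'}\phi\,dl+\kappa(1+L)$. Then
\[
\int_\Sigma\nabla^\perp Y\cdot n\,dx+\frac\ell\pi\|\nabla n\|_2^2\ge2L+\int_\Sigma\zeta\,\nabla^\perp\phi\cdot n\,dx-C(e+\sqrt e).
\]
\end{lemma}

\begin{proof}
\emph{First step: the length of the parallel curves.}
Test $\nabla^\perp\zeta=2[\Gamma]$ with $n$ times a cut-off function. This shows that the part of $\Gamma$ within distance $\frac\kappa8$ of $\supp\phi$ has length at most $P(1+\|\nabla n\|_2)\le P\eps^{-1/2}$.

For a plane arc of length $l$, let $a(t)$ be the area of its $t$-neighbourhood. Then $a(t)-\pi t^2$ is at most $2lt$, and it is concave by a theorem of Sz.-Nagy \cite{SzN}. So for almost every $t$, the parallel curve at distance $t$ has length $a'(t)\le2l+2\pi t$. We apply this to the pieces of a subdivision of $\Gamma$ into arcs of length $\eps^{3/4}$. For almost every $t\le P\eps$, we obtain
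\begin{equation}\label{eq:tube}
\int_{\{d=t\}}\phi\,dl\le2L+P\eps^{1/4}(1+L),\qquad|\{d<t\}\cap\supp\phi|\le P\eps^{1/2}.
\end{equation}

\emph{Second step: constant $g$.}
Let $e'=\int_{\Gamma'}\phi\,dl+P\eps^{1/4}(1+L)$. Off $\Gamma$, define the unit vector field $\tau=\zeta\nabla^\perp d$. Locally in $U$ we have $n=(\cos\varphi,\sin\varphi)$, and then $\curl n=n\cdot\nabla\varphi$. The field $\nabla\varphi$ is well defined and curl free in $U$. Therefore
\[
\int_{\{d<t\}}\zeta\phi\,\tau\cdot\nabla\varphi\,dx=\int(t-d)_+\nabla^\perp\phi\cdot\nabla\varphi\,dx=O(e')
\]
by \eqref{eq:tube}. Now apply the identity $\int\nabla^\perp u\cdot n=-\int u\curl n$ to $u=\phi\zeta1_{\{d<t\}}$. This gives
\begin{gather*}
F(t):=\int_{\{d=t\}}\phi\,\tau\cdot n\,dl=2L-D(t)+O(e'),\\
\text{where}\quad D(t)=-\int_{\{d<t\}}\zeta\phi\,(n-\tau)\cdot\nabla\varphi\,dx .
\end{gather*}
Because $\tau\cdot n=1-\frac12|n-\tau|^2$, it follows from \eqref{eq:tube} that
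\[
\int_{\{d=t\}}\phi\,|n-\tau|^2\,dl\le y(t)^2:=2D(t)+Ce',
\]
where we choose $C$ so large that $y>0$. The coarea formula and the Cauchy--Schwarz inequality yield $(y')^2\le\int_{\{d=t\}}\phi|\nabla n|^2\,dl$.

Set $H=\frac\ell g\int\phi|\nabla n|^2\,dx$. For $t\le C\ell/g$, we then have $|y(t)-y(0)|\le C\sqrt H$, while $y(0)\le C\sqrt{e'}$. Inequality \eqref{eq:hardy}, applied to $y-y(0)$, gives
\[
\int_0^\infty\frac g\ell G'\Bigl(\frac{gt}\ell\Bigr)F(t)\,dt\ge2L-\frac H\pi-C\bigl(e'+\sqrt{e'H}\bigr).
\]
By \eqref{eq:tube}, the left-hand side equals $\int\nabla^\perp Y\cdot n-\int\zeta\nabla^\perp\phi\cdot n+O(e')$.

\emph{Third step: general $g$.}
Write $\phi=\sum_i\phi_i$ by means of a partition of unity in $x_1$ of mesh $\kappa$. Let $g_i$ be the maximum of $g$ on $\supp\phi_i$. By \eqref{eq:tube}, replacing $Y$ with $\sum_i\phi_i\zeta G(g_id/\ell)$ changes its gradient by $O(e)$ in $L^1$. We apply the second step to each of the at most $P$ terms and sum. Since $\sum_i\phi_i/g_i\le1$, we have $\sum_iH_i\le\ell\|\nabla n\|_2^2\le C$. The claim follows with the Cauchy--Schwarz inequality.
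\end{proof}

\subsection{An energy estimate at leading order}

\begin{lemma}\label{lem:first}
Let $0\le\phi_0\le1$ be a translate of a fixed Lipschitz function with compact support. Let $\phi$ be obtained by cutting $\phi_0$ off between the distances $\frac\kappa2$ and $\kappa$ from the centres of the discs. Suppose that $\Gamma$ and $\zeta$ are as above, and that $\nabla^\perp\zeta=2[\Gamma]$ on a neighbourhood of $\supp\phi_0$. Then
\[
\frac{2\Lambda}\pi E\ge(1-o(1))\int_\Gamma f(\phi)\,dl-2\int_\Gamma\phi_0\,d\psi-C\sqrt{|\Gamma'|}-o(1),
\]
where $C$ does not depend on $\phi_0$.
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:core} with $g=1$, and \eqref{eq:dual} with $J=\nabla^\perp Y$. We have $\int J\cdot v=\int J\cdot n$ and $\|J\|_*\le|Y|_{1/2}$. Since $v\to0$ locally,
\[
\int\zeta\nabla^\perp\phi\cdot n\,dx=\int\zeta\nabla^\perp\phi_0\cdot\nabla\psi\,dx+o(1)=-2\int_\Gamma\phi_0\,d\psi+o(1).
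\]
As $f(\phi)\ge\phi$, it remains to show that $|Y|_{1/2}^2\le\frac4\pi\Lambda\int_\Gamma\phi^2\,dl+C(1+L)\log\Lambda$.

By \eqref{eq:tube}, we have $\|\nabla Y\|_2^2\le C(1+L)/\ell$ and $\|Y-\phi\zeta\|_1\le C(1+L)\ell$. If the segment $[x,x+h]$ meets $\Gamma$ at $x'$, then $|D_h(\phi\zeta)(x)|\le2\phi(x')+P|h|$. Otherwise $|D_h(\phi\zeta)(x)|\le P|h|$. Hence
\[
\|D_h(\phi\zeta)\|_2^2\le4\int_\Gamma\phi^2|h\cdot\nu|\,dl+P(1+L)|h|^2
\]
for small $h$. Also $\|D_h(\phi\zeta)\|_2^2\le C(1+L)\min\{|h|,1\}$, because $\phi\zeta$ is bounded in $\mathrm{BV}$ by $C(1+L)$. We use these estimates in \eqref{eq:norm} for $|h|\le\ell$, for $\ell\le|h|\le1/P$, and for $|h|\ge1/P$, respectively.
\end{proof}

\section{A network of walls}

\subsection{The separatrices}

Extend $n$ from outside of the discs to a smooth vector field $\tilde n$ on $\Sigma$ with exactly two zeros. These are a hyperbolic source at the centre of the vortex disc and a hyperbolic saddle $S$ at the centre of the other disc. By Peixoto's theorem \cite{PdM}, after an arbitrarily small perturbation of $n$ and $\tilde n$, we may assume that there is no homoclinic orbit and that there are only finitely many periodic orbits. A \emph{trajectory} is a simple arc in $\Sigma$ that follows $\tilde n$, possibly passing through $S$.

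\begin{lemma}\label{lem:detour}
For small $\eps$, there is no trajectory of either of the following kinds.
\begin{enumerate}
\item[(a)] It begins and ends on a circle $\{x_1=s\}$, stays on one side of this circle, and its maximal distance from it is $0.99$.
\item[(b)] It runs within a horizontal strip of height $1.98$ from one side to the other, its horizontal extent is at most $2$, and the first coordinates of its end points differ by at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that such trajectories exist along a subsequence. Prolong each of them at both ends by segments of small length $2\beta$, perpendicular to the circle or to the sides of the strip. The resulting arc $\Gamma$ divides a half-cylinder, or a strip of height less than $2$, into two parts. This defines $\zeta$.

Choose $\phi_0=\frac12$ on a band or rectangle containing the trajectory, with $\phi_0$ decreasing linearly to $0$ within distance $\beta$. The trajectory has length at least $1.98-C\kappa$ in the set where $\phi=\frac12$. Its end points have distance at most $1.01$ in $\Sigma$. Lemma \ref{lem:first}, \eqref{eq:lip}, and \eqref{eq:budget} then give
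\[
0.43>\tfrac34\cdot1.98-1.01-C\sqrt\beta=0.475-C\sqrt\beta .
\]
This is false for small $\beta$.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $\eps$ be small. After a vertical translation and lifting to $\R^2$, the source lies on the lines $x_2=\pm1$, and the following holds.
\begin{enumerate}
\item[(i)] The stable separatrices $\tilde A_\pm$ of $S$ lie in $\{\pm x_2\ge-0.98\}$. Followed backwards, $\tilde A_\pm$ comes arbitrarily close to the line $x_2=\pm1$.
\item[(ii)] The unstable separatrices $\tilde T_\pm$ tend to $x_1=\pm\infty$. If we run through $\tilde A_-\cup\tilde A_+$ from below to above, then $\tilde T_+$ leaves to the right.
\item[(iii)] Along $\tilde A_\pm\cup\tilde T_+$, the coordinate $x_1$ never drops by more than $0.99$ below an earlier value. Along $\tilde A_\pm\cup\tilde T_-$, it never rises by more than $0.99$.
\end{enumerate}
\end{lemma}

\begin{proof}
A periodic orbit that winds around the cylinder would contain a trajectory of type (a) or (b). Any other periodic orbit encloses total index $1$, so it encloses the source and not $S$. Let $K$ be the closed disc bounded by the outermost periodic orbit. If there is no periodic orbit, let $K$ be the source.

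Backward orbits are bounded. By the Poincar\'e--Bendixson theorem, all orbits outside of $K$, other than $S$ and its unstable separatrices, tend to $\partial K$ in backward time. Hence $K$ is repelling. Let $W$ be the stable manifold of $S$. Every forward orbit outside of $K\cup W$ then tends to $x_1=\pm\infty$.

The basins $B_\pm$ of the two ends are open and disjoint, so $K\cup W$ separates the ends. Consequently, the two stable separatrices of a lift of $S$ come from different lifts of $K$. The boundary of $B_\pm$ cannot be contained in $K$, so it contains $S$. Thus each of $B_\pm$ contains one unstable separatrix. The lift of $K\cup W$ is a chain that runs upwards with $B_+$ on its right. This proves (ii).

A larger drop or rise than allowed in (iii) would have to be reversed later, and this would produce a trajectory of type (a). So (iii) holds. In particular, each stable separatrix has horizontal extent at most $0.99$. By (b), its vertical extent is at most $1.98$. In backward time it converges to a lift of the source or spirals around it. The heights of the two lifts therefore differ by exactly $2$, and (i) follows.
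\end{proof}

We now cut the separatrices down to a cross in $\overline\Omega$. Let $A_\pm$ be the part of $\tilde A_\pm$ after its last visit to the line $x_2=\pm(1-\kappa)$. Prolong it vertically to a point $z_\pm$ on the line $x_2=\pm1$. Let $z_0\in\{z_-,z_+\}$ be a point where $\psi$ takes the smaller of its two values. Translate horizontally so that $z_0$ has first coordinate $0$. In $\Sigma$, both of the points $(0,\pm1)$ then represent $z_0$.

Let $T_\pm$ be the part of $\tilde T_\pm$ up to the first time when $|x_2|=1-\kappa$ or $\pm x_1=\Lambda^2$. Prolong it vertically to the nearest point of $\partial\Omega$, and let $s_\pm$ be the first coordinate of this point. Finally, replace $A_\pm$ after its first visit to $\overline{B_\kappa(S)}$, and $T_\pm$ before its last visit, by radii of this disc.

Let $A=A_-\cup A_+$, $T=T_-\cup T_+$, and $\Gamma=A\cup T$. The four arcs meet only at $S$, and incoming and outgoing arcs alternate there. Hence there is $\zeta:\Omega\to\{\pm1\}$ with $\nabla^\perp\zeta=2[\Gamma]$. By Lemma \ref{lem:sep}(iii), we have $A\subset\{|x_1|<2\}$ and $T_\pm\subset\{\pm x_1>-1\}$.

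We claim that $s_-<0<s_+$. If $T_+$ ends on the line through $z_0$, then $s_+>0$ by Lemma \ref{lem:sep}(ii). Suppose that it ends on the other line and that $s_+\le0$. Then the path from $z_0$ along the separatrices stays in $\{|x_1|\le0.99\}$ until it has crossed $\Omega$. Its initial part is of type (b), which is impossible. The argument for $s_-$ is the same.

\subsection{The backflow}

Let $u_\pm\in[0,1]$ be minimal with $A\subset\{-1-u_-\le x_1\le1+u_+\}$. Define
\[
g(x_1)=\gamma(\pm x_1-u_\pm)\quad\text{for }\pm x_1\ge0 .
\]
Thus $g=\gamma_0$ on $A$. For $s>1$ with $s+u_+<s_+$, let $y_+(s)$ be the height of the lowest point of $T_+$ on the line $x_1=s+u_+$. For all other $s>1$, let $y_+(s)\in\{\pm1\}$ be the height of the end point of $T_+$. Define $y_-$ in the same way. We measure the deviation of $\Gamma$ from $\Gamma_*$ by
\[
\X=(|A|-2)+\X_T+\sum_\pm\int\frac{y_\pm^2}R\,d\omega,\qquad\X_T=\int_Tf(g)\,dl-\int_{s_-}^{s_+}f(g)\,dx_1 .
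\]
All three terms are nonnegative, and $\int_\Gamma g\,dl\le C(1+\X)$.

If $\X\to0$, then $u_\pm=0$ eventually and $s_\pm\to\pm\infty$. Moreover, $\Gamma\to\Gamma_*$ locally in the Hausdorff distance, and the weighted lengths $\int_\Gamma g\,dl$ converge. We also have
\begin{equation}\label{eq:nearline}
\int_{\Gamma\cap\{|x_2|\ge1-r\}}g^2\,dl\le C(r+\X)\quad\text{for }r\le\tfrac12 .
\end{equation}
This is trivial unless $\X$ is small. In that case, $A$ contributes at most $2r+|A|-2$, and $T$ meets the set only where $|x_1|>2$. There we use $g^2\le R^{-4}$ and the last two terms of $\X$.

\begin{proposition}\label{prop:back}
There is a vector field $b$ on $\Sigma$ such that $j=g[\Gamma]-b$ satisfies
\begin{gather}
\int j\cdot\nabla\psi\le0,\qquad\Bigl|\int j\,\Bigr|^2\le C\X,\label{eq:j}\\
\int_\Gamma f(g)\,dl-2\|b\|_1\ge c_0+c\X .\label{eq:calib}
\end{gather}
Furthermore, $\|b\|_{3/2}+\int|x_1|^{1/2}|b|\,dx\le C$, and $\|b\|_{L^{3/2}(|x_1|>K)}\to0$ uniformly as $K\to\infty$. If $\X\to0$, then $b\rightharpoonup b_*$.
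\end{proposition}

\begin{proof}
We describe the part of $b$ that belongs to $T_+$, and write $u=u_+$ and $y=y_+$.

\emph{First step: construction.}
For $s>1$, let $\bar s=\min\{s+u,s_+\}$. We join $z_0$ to the point $(\bar s,y(s))$ by the paths
\[
t\mapsto\bigl(t\bar s,\ \pm(1-t)+ty(s)+\xi\min\{t,1-t\}\bigr),\qquad0\le t\le1 .
\]
The two signs have the weights $\frac12(1\pm y(s))$, and $\xi$ is uniformly distributed in $[-a,a]$. We take $a=\frac12|y(s)|$ if $s+u<s_+$. Otherwise we take $a=a_0\min\{1,s_+\}$ for a small constant $a_0$. Let $b^1$ be the superposition of these paths with respect to $\omega$. For each $s$, their mean vertical displacement is zero.

On almost every circle $x_1=s+u$, the crossings of $T_+$ alternate in direction. If $s+u<s_+$, then the lowest one points to the right, and we discard it. An even number of crossings remain. They divide the circle into arcs, and one of the two families of alternate arcs has total length at most $1$. Let $b^2$ be the vertical field of modulus $|g'|$ on this family, oriented towards the crossings that point to the right. Set $b^2=0$ on the circle if no crossing remains.

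Let $b$ be the sum of $b^1+b^2$ for both ties. For $\chi\in C^1(\overline\Omega)$, an integration by parts along $\Gamma$ gives
\begin{multline}\label{eq:parts}
\int_\Gamma g\,d\chi=-\gamma_0\bigl(\chi(z_-)+\chi(z_+)\bigr)+\sum_\pm\int\chi(\bar s_\pm,y_\pm)\,d\omega\\
+\text{(contribution of the remaining crossings)} .
\end{multline}
If $\chi$ is a function on $\Sigma$, it follows that
\[
\int j\cdot\nabla\chi=-\gamma_0\bigl(\chi(z_-)+\chi(z_+)-2\chi(z_0)\bigr).
\]
For $\chi=\psi$, this is nonpositive by the choice of $z_0$. For $\chi=x_1$, we obtain $|\int j_1|^2\le C(|A|-2)$.

Let $\mathcal E$ be the set of values of $x_1$ for which crossings remain. Then $\X_T\ge2\int_{\mathcal E}f(g)\,dx_1$. Since $|g'|\le f(g)/\sqrt2$, the vertical parts for both ties together satisfy
\begin{equation}\label{eq:vertical}
2\|b^2\|_1\le2\int_{\mathcal E}|g'|\,dx_1\le\X_T/\sqrt2 .
\end{equation}
Using \eqref{eq:parts} with $\chi=x_2$, we find that $\int j_2=\sum_\pm\int y_\pm\,d\omega+O(\min\{1,\X_T\})$. The Cauchy--Schwarz inequality and $\int R\,d\omega<\infty$ now give \eqref{eq:j}.

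\emph{Second step: the calibration inequality.}
Since $f'(\gamma)=2(1-\gamma)$, we have $\int_0^{s_+}f(g)\,dx_1=2\int(1-\gamma)\bar s\,d\omega$. Let $l(s)$ be the mean length of the paths belonging to $s$. Note that $(1-\gamma)s-R=-1/R$.

Suppose first that $s+u<s_+$. We use Jensen's inequality and the identity $\sum_\pm\frac12(1\pm y)(1\mp y)^2=1-y^2$. They give
\[
l(s)\le\sqrt{(s+u)^2+1-\tfrac34y^2}\le u+R-\frac{3y^2}{8R},
\]
and therefore
\[
(1-\gamma)\bar s-l\ge-\frac1R-\gamma u+\frac{3y^2}{8R}.
\]
For the other $s$, we have $l(s)\le s_++a_0^2/(1+s_+)$. Since $s_+\le s+u$ and $\gamma s\le\frac1{2R}$,
\[
(1-\gamma)\bar s-l\ge-\frac1R-\gamma u+\frac1{2R}-\frac{a_0^2}{1+s_+}.
\]
The $\omega$-mean of $1/R$ over these $s$ is at least $c/(1+s_+)$. So for small $a_0$, we obtain from \eqref{eq:numbers} that
\[
\int_0^{s_+}f(g)\,dx_1-2\|b^1\|_1\ge\frac12-\frac\pi4-\gamma_0^2u+\frac12\int\frac{y^2}R\,d\omega .
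\]
If $u_++u_->0$, then $A$ has horizontal extent at least $1+u_++u_-$. In any case, $u_++u_-\le\sqrt5\,(|A|-2)$. We add the estimates for both ties, the term $\int_Af(g)\,dl=\frac12|A|$, and $\X_T$, and we use \eqref{eq:vertical}. Since $\sqrt5\gamma_0^2<\frac12$, this gives \eqref{eq:calib}.

\emph{Third step: integrability.}
We have $|b^2|\le|g'|$. The paths that end at the end point of $T_+$ have total weight $g(s_+)$ and fill a rhombus. Their $L^{3/2}$-norm is at most $Cg(s_+)(1+s_+)^{2/3}$, by direct computation.

Consider the other paths, which have bounded slopes. For fixed $s$, $t$, and sign, the height is uniformly distributed in an interval of length $|y|\min\{t,1-t\}$. This interval lies within distance $2t|y|$ of $\pm(1-t)$. For a test function $F$, let $F^\sharp$ be the square root of the vertical maximal function of $F^2$. The mean of $|F|$ over the interval is then at most $C(1-t)^{-1/2}F^\sharp(t\bar s,\pm(1-t))$.

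The map $(s,t)\mapsto(t\bar s,\pm(1-t))$ has Jacobian $t$, and $\|F^\sharp\|_3\le C\|F\|_3$. By duality, the paths with $s>K$ have $L^{3/2}$-norm at most
\[
C\left(\int_K^\infty\!\!\int_0^1\bigl(sR^{-3}\bigr)^{3/2}\,t^{-1/2}(1-t)^{-3/4}\,dt\,ds\right)^{2/3}\le CK^{-4/3}.
\]
The bound for $\int|x_1|^{1/2}|b|$ follows from $\int s^{3/2}\,d\omega<\infty$. If $\X\to0$, then $y_\pm\to0$ in measure and $\|b^2\|_1\to0$, so $b\rightharpoonup b_*$.
\end{proof}

\subsection{Stray field estimates}

Let $\Xi$ be the bounded harmonic function in $\Omega$ with the same boundary values as $\zeta$. These values have four jumps, at the end points $p_i$ of $\Gamma$, so $|\nabla\Xi|\le C+C\sum_i|x-p_i|^{-1}$. The function $Z^0=g(\zeta-\Xi)$ has zero trace on $\partial\Omega$, and we regard it as a function on $\Sigma$. The field
\[
k=2j-\nabla^\perp Z^0=-2b-\zeta\nabla^\perp g+\nabla^\perp(g\Xi)
\]
has the same integrability properties as $b$.

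Let $\eta$ be a cut-off function with $|\nabla\eta|\le C/\kappa$. We require that it vanishes where $|x_2|\ge1-\frac\kappa2$, $|x-S|\le\frac\kappa2$, or $|x_1|\ge2\Lambda^2$, and that it equals $1$ at distance at least $\frac\kappa2$ from this set. Near $\partial\Omega$ and $S$, the cross consists of segments, and $Z^0$ decays exponentially for $|x_1|>\Lambda^2$. Hence
\begin{equation}\label{eq:cut}
\|(1-\eta)Z^0\|_{\mathrm{BV}}\le C\kappa\log\tfrac1\kappa .
\end{equation}
Our test field is
\[
J=\nabla^\perp Z+k,\qquad Z=\eta g\bigl(\zeta\,G(gd/\ell)-\Xi\bigr).
\]

\begin{proposition}\label{prop:stray}
We have
\[
\|J\|_*^2\le\frac4\pi\Lambda\int_\Gamma g^2\,dl+o(\Lambda)\X+C .
\]
If $\X\to0$, then $C$ may be replaced by $\mathcal R(Z_*)+\mathcal C(G)+o(1)$.
\end{proposition}

\begin{proof}
\emph{First step: differences of $Z$.}
Let $|h|\le\frac12$. For pairs $x,x+h\in\Omega$, we write $D_hZ^0=g\,D_h\zeta+\text{remainder}$. The remainder is bounded and has $L^{3/2}$-norm $O(|h|)$. Moreover,
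\[
\int g^2|D_h\zeta|^2\,dx\le4(1+C|h|)\int_\Gamma g^2|h\cdot\nu|\,dl .
\]
The pairs on opposite sides of $\partial\Omega$ contribute at most $C\int_{\{|x_2|\ge1-|h|\}}(Z^0)^2\,dx$. To estimate this, compare $\zeta$ and $\Xi$ with their boundary values along vertical lines. By \eqref{eq:nearline}, and because $\Gamma$ is vertical within distance $\kappa$ of $\partial\Omega$, the integral is at most $C|h|^2+C\X|h|1_{|h|\ge\kappa}$. H\"older's inequality then gives
\[
\|D_hZ^0\|_2^2\le4\int_\Gamma g^2|h\cdot\nu|\,dl+C(1+\X)|h|^{4/3}+C\X|h|1_{|h|\ge\kappa}.
\]
Apply \eqref{eq:tube} on slabs of unit width. This shows that $\int g|Z-\eta Z^0|\,dx\le C(1+\X)\ell$ and $\|\nabla Z\|_2^2\le C(1+\X)/\ell$. Together with \eqref{eq:cut} and $|Z|+|Z^0|\le Cg$, we obtain
\begin{align}
\|D_hZ\|_2^2&\le\|D_hZ^0\|_2^2+C(1+\X)\ell+C|h|\kappa\log\tfrac1\kappa,\label{eq:mid}\\
\|D_hZ\|_2^2&\le C(1+\X)|h|^2/\ell .\label{eq:small}
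\end{align}
By \eqref{eq:norm}, it follows that
\begin{equation}\label{eq:Z}
|Z|_{1/2}^2\le\frac4\pi\Lambda\int_\Gamma g^2\,dl+C\X\log\Lambda+C,\qquad\|Z\|_{H^{1/3}}^2\le C(1+\X).
\end{equation}

\emph{Second step: the limit.}
Suppose that $\X\to0$. Then $Z\to Z_*^0=g_*(\zeta_*-\Xi_*)$ in $L^2$, and hence in $H^{1/3}$. Here $\Xi_*$ is the harmonic function with the boundary values of $\zeta_*$. We claim that $\ell^{-1}\|D_{\ell h}Z\|_2^2\to B(h)$ for every fixed $h$.

By \eqref{eq:tube}, the regions near $S$, near $\partial\Omega$, and near infinity contribute at most a multiple of $\int g\,dl$ over these regions, which is arbitrarily small. Divide a compact part of an open arm into intervals of length $K\ell$, for large fixed $K$. The length of $\Gamma$ over this part converges to the length of the part itself. So, apart from a fraction $o(1)$ of the intervals, the length of $\Gamma$ over the tripled interval is $3K\ell+o(\ell)$. Near such an interval, $\Gamma$ is within $o(\ell)$ of a segment parallel to the arm, and $\zeta G(gd/\ell)$ is uniformly close to the one-dimensional profile. The exceptional intervals carry a part of $\Gamma$ of length $o(1)$, and they contribute $o(1)$. This proves the claim.

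Now split the integral \eqref{eq:norm} at $|h|=K\ell$ and $|h|=1/K$. In the inner range, we use the claim, \eqref{eq:small}, and dominated convergence. In the outer range, we use the $L^2$-convergence. In the middle range, \eqref{eq:mid} gives at most
\[
\frac4\pi\log\frac1{K^2\ell}\int_\Gamma g^2\,dl+CK^{-1/3}+C\X\log\Lambda+o(1).
\]
Letting $K\to\infty$, we see that the additive constant in the first inequality of \eqref{eq:Z} may be replaced by $\mathcal R(Z_*^0)+\mathcal C(G)+o(1)$.

\emph{Third step: adding $k$.}
We have
\[
\|J\|_*^2\le|Z|_{1/2}^2+2\langle\nabla^\perp Z,k\rangle_*+\|k\|_*^2 .
\]
The middle term pairs $Z\in H^{1/3}$ with $k\in L^{3/2}\subset H^{-1/3}$ through a Fourier multiplier of modulus at most $1$. At low frequencies, \eqref{eq:j} and the moment bound give $|\hat k(\xi)|^2\le C\X+C|\xi|$. So the frequencies $|\xi|\le\beta\le1$ contribute at most $C\X\log\frac1{\hat q}+C\beta$ to $\|k\|_*^2$. The first statement follows.

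If $\X\to0$, then $k\rightharpoonup\nabla^\perp(Z_*-Z_*^0)$ in $L^{3/2}$ by \eqref{eq:Zstar}. The convergence is strong in the inhomogeneous space $H^{-1/2}$, by the compact embedding and the uniform decay. Up to $o(\Lambda)\X+o(1)$, the last two terms are therefore bounded by
\[
2\langle Z_*^0,Z_*-Z_*^0\rangle_{1/2}+|Z_*-Z_*^0|_{1/2}^2=\mathcal R(Z_*)-\mathcal R(Z_*^0).\qedhere
\]
\end{proof}

\section{Proof of the main results}

\subsection{A lower bound for the energy}\label{sect:lower}

We prove Theorem \ref{thm:energy}(i).

\paragraph{First step: combine the estimates}
Apply Lemma \ref{lem:core} with $\phi=\eta g$. The exceptional set $\Gamma'$ consists of the segments that we have added to the separatrices. Since $g\le C\kappa$ at $|x_1|=\Lambda^2$, we have $e\le C\kappa(1+\X)$. Using \eqref{eq:cut} and $|n|\le1$, we obtain
\[
\int J\cdot n\,dx+\frac\ell\pi\|\nabla n\|_2^2\ge2\int_\Gamma g\,dl-2\|b\|_1-C\Lambda^{-2}(1+\X).
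\]
The difference $J-2j$ is a rotated gradient. So $\int J\cdot v\ge\int J\cdot n$ by \eqref{eq:j}. We insert this into \eqref{eq:dual} and use Proposition \ref{prop:stray} and \eqref{eq:calib}. The result is
\[
\frac{2\Lambda}\pi\Bigl(E-\frac q2\|n_2\|_2^2\Bigr)\ge c_0+(c-o(1))\X-\frac C\Lambda .
\]
In view of \eqref{eq:budget}, this forces $\X\to0$. The second statement of Proposition \ref{prop:stray} now applies, and it gives
\[
E\ge\frac{\pi c_0}{2\Lambda}-\frac{\pi^2}{8\Lambda^2}\bigl(\mathcal R(Z_*)+\mathcal C(G)+o(1)\bigr)+\frac q2\|n_2\|_2^2 .
\]
The profile $G$ is arbitrary. Once we know that $n\to n_*$, inequality \eqref{eq:main} follows from \eqref{eq:numbers} and Fatou's lemma.

\paragraph{Second step: identify the limit}
Normalise $\psi$ by $\psi(z_0)=0$. By \eqref{eq:lip}, a subsequence converges locally uniformly to a $1$-Lipschitz function $\psi_\infty$ on $\Sigma$, and $n\rightharpoonup\nabla\psi_\infty$. Apply Lemma \ref{lem:first} to $\Gamma$, with $\phi_0\in C_0^\infty(\Omega)$, and pass to the limit. By approximation, we obtain
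\[
\int_{\Gamma_*}\bigl(f(\phi)-2\phi\,\partial_\tau\psi_\infty\bigr)\,dl\le c_0
\]
for every integrable $\phi:\Gamma_*\to[0,1]$. For $\phi=g_*$, the left-hand side equals $4-c_0-2\int b_*\cdot\nabla\psi_\infty$ by \eqref{eq:numbers} and \eqref{eq:Zstar}. This is at least $4-c_0-\pi=c_0$. So $g_*$ maximises the integrand pointwise, which means that $\partial_\tau\psi_\infty=1-g_*$. Thus $\psi_\infty=\psi_*$ on $\Gamma_*$.

Almost every point of $\Sigma$ lies on a segment with both ends on $\Gamma_*$, along which $\psi_*$ has slope $1$. As $\psi_\infty$ is $1$-Lipschitz, it follows that $\psi_\infty=\psi_*$ everywhere. Finally, $|n|\le1=|n_*|$, so the convergence $n\to n_*$ is strong in $L^2_\loc$. \qed

\subsection{An upper bound for the energy}

We prove Theorem \ref{thm:energy}(ii). Fix $\theta>0$, and choose $V$ and $G$ as in Lemma \ref{lem:profile}. Constants may depend on $V$ and $G$, except for $C_0$ below. We write $g=g_*$.

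\paragraph{First step: insert the cores}
Near each arm of $\Gamma_*$, let $s$ be the tangential coordinate, and let $t$ be the normal coordinate with $\zeta_*=\sgn t$. We regard $g$ as a function of $s$. Let $\lambda(s)$ be a quarter of the minimum of $1$ and the distance to the ends of the arm. Set $\chi=\chi_0(t/\lambda(s))$, where $\chi_0\in C_0^\infty((-1,1);[0,1])$ is a fixed even function equal to $1$ near $0$. The supports for different arms do not overlap. Let $r$ denote the distance to $\{0,(0,\pm1)\}$. Define
\[
a=\Lambda^{-1}V(gt/\ell),\qquad\alpha=\arccos(1-ga)-\arccos(1-g).
\]
Let $n$ be the unit field whose angle with the direction $\tau$ of the arm exceeds that of $n_*$ by $\chi\alpha$, on the same side of $\tau$. Away from the supports, set $n=n_*$. Then $n=\tau$ on the open arms, and $n$ has degree $1$ at $(0,\pm1)$ and degree $-1$ at $0$. It has the same reflection symmetries as $n_*$, so $\rho=\curl n$ is odd in both $x_1$ and $x_2$.

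Let $\mu=\min\{\Lambda,1+|\log(g|t|)|\}$. The properties of $V$ give $|a-1|+|t\,\partial_t\sqrt a|\le C\mu/\Lambda$. Hence
\[
|\alpha|+|t\,\partial_t\alpha|+r|\partial_s\alpha|\le C\sqrt g\,\mu/\Lambda,\qquad\text{where }\sqrt g\le C/\max\{1,r\}.
\]
Off $\Gamma_*$, we have $\curl n_*=0$ and $|\nabla n_*|\le C/r$. Moreover, the angle between $n$ and $\tau$ differs from $\arccos(1-ga)$ by at most $C|t|/r$. Writing $\rho=n\cdot\nabla\varphi$ for the phase $\varphi$ of $n$, we find that
\begin{equation}\label{eq:rho}
\Lambda\rho=-\chi g\,\partial_t\bigl(V(gt/\ell)\bigr)+O(\mu/r)
\end{equation}
on the supports, and $\rho=0$ elsewhere. The remainder is dominated by a fixed function in $L^{3/2}(\Sigma)$.

In the discs of radius $\eps$ about the two singular points, we have $|\nabla n|\le C/r$. There we multiply $n$ by $\sin\frac{\pi r}{2\eps}$ and set $m_3=\cos\frac{\pi r}{2\eps}$. This produces an element of $\mathcal M_{\eps,2}$. It changes $\rho$ by $O(\eps^{1/2})$ in $L^{4/3}$, and therefore in $\dot H^{-1/2}$, which we may ignore.

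Apart from $\chi\partial_t\alpha$, all terms in $\nabla n$ are $O(1/r)$. Since $(\partial_t\alpha)^2=4g(\partial_t\sqrt a)^2/(2-ga)$, dominated convergence gives
\begin{equation}\label{eq:ex}
\frac\eps2\int|\nabla m|^2\,dx=\frac{c_0}{\Lambda^2}\int_\R\bigl((\sqrt V)'\bigr)^2dt+o(\Lambda^{-2}),\qquad\|n_2\|_2^2\to1+\frac\pi2 .
\end{equation}

\paragraph{Second step: complete the square}
For each arm, let $Z_i=\chi g\,G(gt/\ell)$. The function $Z'=Z_*-\sum\chi g\sgn t$ belongs to $W^{1,3/2}(\Sigma)$. With $Z=Z'+\sum_iZ_i$, we have the identity
\begin{equation}\label{eq:square}
\frac12|\rho|_{-1/2}^2=\frac\pi{2\Lambda}\int\nabla^\perp Z\cdot n\,dx-\frac{\pi^2}{8\Lambda^2}|Z|_{1/2}^2+\frac1{2\Lambda^2}\Bigl|\Lambda\rho+\frac\pi2|\nabla|Z\Bigr|_{-1/2}^2 .
\end{equation}
By \eqref{eq:Zstar}, and because $n\cdot n_*=\cos(\chi\alpha)$,
\[
\int\nabla^\perp Z_*\cdot n=4-\pi+O(\Lambda^{-2})=2c_0+O(\Lambda^{-2}).
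\]
By \eqref{eq:rho}, and because $Z\to Z_*$ in $L^3$,
\[
\int\nabla^\perp(Z-Z_*)\cdot n=-\int(Z-Z_*)\rho\,dx=-\frac{c_0}\Lambda\int_\R G'V\,dt+o(\Lambda^{-1}).
\]
Furthermore, $\|D_hZ\|_2^2=\|D_hZ_*\|_2^2+O(\ell)$ and $\ell^{-1}\|D_{\ell h}Z\|_2^2\to B(h)$. We split \eqref{eq:norm} into the same three ranges as in the proof of Proposition \ref{prop:stray}, and use \eqref{eq:Theta} in the middle one. This gives
\[
|Z|_{1/2}^2\ge\frac4\pi c_0\Lambda+\mathcal R(Z_*)+\mathcal C(G)-o(1).
\]

\paragraph{Third step: decompose the remainder}
Let $M=V'-\frac\pi2|\partial_t|G$, so that $|M|_{-1/2}^2\le2\theta$. We claim that
\begin{equation}\label{eq:rem}
\Lambda\rho+\frac\pi2|\nabla|Z=-\sum\chi g\,\frac g\ell M\Bigl(\frac{gt}\ell\Bigr)+r_\eps,
\end{equation}
where the sum has $\dot H^{-1/2}$-norm at most $C_0\sqrt\theta$, and the family $(r_\eps)$ is relatively compact in $\dot H^{-1/2}$.

To estimate the sum, we use $|\xi|\ge|\xi_t|$ for the Fourier variable and argue on each normal line. The one-dimensional norm is invariant under the scaling of $M$. Multiplication by $\chi_0(t/\lambda)$ is bounded on odd functions in $\dot H^{1/2}$, uniformly in $\lambda$, by the Poincar\'e inequality. Since $\int_{\Gamma_*}g^2\,dl=c_0$, the bound follows by duality.

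All terms in \eqref{eq:rem} are odd in $x_2$, so the homogeneous and inhomogeneous norms are equivalent. Bounded sets in $L^{3/2}$ with uniformly small tails are then relatively compact. Up to constant factors, $r_\eps$ is a sum of four kinds of terms.
\begin{itemize}
\item The remainder in \eqref{eq:rho} is dominated in $L^{3/2}$.
\item The term $|\nabla|Z'$ belongs to $\dot H^{-1/2}$ and does not depend on $\eps$.
\item The commutators $g\,[|\partial_t|,\chi]\,G(gt/\ell)$ have $L^{3/2}$-norm at most $Cg\lambda^{-1/3}$ on each normal line, by scaling. They are $O(g\lambda/t^2)$ for $|t|\ge2\lambda$. On the ties, they are periodised in $t$. As $\int_{\Gamma_*}g^{3/2}\lambda^{-1/2}\,dl<\infty$, they are bounded in $L^{3/2}$, with uniformly small tails.
\item For the terms $(|\nabla|-|\partial_t|)Z_i$, we use $(|\xi|-|\xi_t|)^2/|\xi|\le|\xi_s|$. The functions $Z_i$ are bounded, converge in $L^2$, and satisfy $|\partial_sZ_i|\le C/r$. Hence $\|D_{he_s}Z_i\|_2^2\le C|h|^{3/2}$, and $|\partial_s|^{1/2}Z_i$ converges in $L^2$.
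\end{itemize}
This proves the claim. It suffices to bound the energy along subsequences, so we may assume that $r_\eps\to r_0$. The limit is odd in both variables.

\paragraph{Fourth step: correct the tails}
Let $p$ be a smooth function that is odd in both variables and has compact support in $\Omega\setminus\Gamma_*$. Rotate $n$ by the additional angle $p/\Lambda$. This adds $\div(p\,n_*)+o(1)$ to $\Lambda\rho$ in $L^{3/2}$. It does not affect \eqref{eq:ex} or the estimates of the second step.

The functions $\div(p\,n_*)$ are dense in the subspace of $\dot H^{-1/2}$ that is odd in both variables. Indeed, suppose that $u\in H^{1/2}(\Sigma)$ is odd in both variables and annihilates all of them. Then $n_*\cdot\nabla u=0$ in each quadrant of $\Omega$, so $u$ is constant along almost every line of the field $n_*$. These lines end transversally on the ties. On the other hand, an odd function in $H^{1/2}$ satisfies Hardy's inequality $\int_\Omega u^2/|x_2|\,dx<\infty$. This is possible only if $u=0$.

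We can therefore choose $p$ such that $|r_0+\div(p\,n_*)|_{-1/2}\le\sqrt\theta$.

\paragraph{Fifth step: combine the estimates}
The first term of $\mathcal D(V,G)$ is at most $\theta$. Hence \eqref{eq:ex} and \eqref{eq:square} yield
\[
E_{\eps,q}(m)\le\frac{\pi c_0}{2\Lambda}+\frac1{\Lambda^2}\Bigl(-\frac{\pi^2}8\bigl(\mathcal R(Z_*)+\mathcal C(G)\bigr)+C_1\theta+o(1)\Bigr)+\Bigl(\frac{2+\pi}4+o(1)\Bigr)q
\]
for an absolute constant $C_1$. Take $q=\Lambda^{-2}$ and compare this with the lower bound, which holds for every profile. It follows that $\mathbb W$ is finite. The middle term is at most $(\mathbb W+C_1\theta+o(1))/\Lambda^2$, and the construction does not depend on $q$. A diagonal argument as $\theta\searrow0$ completes the proof of Theorem \ref{thm:energy}. \qed

\subsection{The internal length scale}\label{sec:period}

We prove Theorem \ref{thm:period}. Rescaling to period $2$ gives
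\[
\sigma(w)=\frac12\inf_{\mathcal M_{2\eps/w,2}}E_{2\eps/w,\,qw/2}.
\]
Consider a sequence of periods $w=zw_*$ with $\log z=o(\Lambda_0)$. Let $\Lambda(w)$ be the value of $\Lambda$ for the parameter $2\eps/w$. Then
\[
\Lambda(w)\sim\Lambda_0\qquad\text{and}\qquad\Lambda(w)-\Lambda(w_*)=(1+o(1))\log z,
\]
and Theorem \ref{thm:energy} applies. Set $c_1=\pi(4-\pi)/8$. By the definition of $w_*$, we have $(2+\pi)qw/16=c_1z/\Lambda_0^2$.

Suppose that $\sigma(w)\le(c_1+o(1))/\Lambda_0$. By Theorem \ref{thm:energy}(ii), this is true whenever $z$ is bounded. The two parts of that theorem give
\[
\sigma(w)=\frac{c_1}{\Lambda(w)}+\frac{\mathbb W+o(1)}{2\Lambda_0^2}+(1+o(1))\frac{c_1z}{\Lambda_0^2}.
\]
Therefore
\begin{equation}\label{eq:final}
\Lambda_0^2\bigl(\sigma(w)-\sigma(w_*)\bigr)=c_1(z-1-\log z)+o(1+z+|\log z|).
\end{equation}
This proves \eqref{eq:period}.

Next we claim that there is $\beta>0$ such that, for small $\eps q$,
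\[
\Lambda_0^2\bigl(\sigma(w)-\sigma(w_*)\bigr)\ge c_1/10\quad\text{for all }w\in I\text{ with }z\notin[\tfrac12,2].
\]
Otherwise we could choose counterexamples with $\beta\to0$ and $\eps q\to0$. They would satisfy $\log z=o(\Lambda_0)$ and $\sigma(w)\le(c_1+o(1))/\Lambda_0$, and they would contradict \eqref{eq:final}.

Since $w_*\in I$ for small $\eps q$, any $w$ and $m$ as in the theorem must have $z\in[\frac12,2]$ eventually. Then \eqref{eq:period} gives $z\to1$. The convergence of $m$ follows from Theorem \ref{thm:energy}(i). \qed

\begin{thebibliography}{99}

\bibitem{ARS} F. Alouges, T. Rivi\`ere, and S. Serfaty, \emph{N\'eel and cross-tie wall energies for planar micromagnetic configurations}, ESAIM Control Optim. Calc. Var. 8 (2002), 31--68.

\bibitem{AE} J.-P. Aubin and I. Ekeland, \emph{Applied Nonlinear Analysis}, Wiley, New York, 1984.

\bibitem{DKO} A. DeSimone, H. Kn\"upfer, and F. Otto, \emph{2-d stability of the N\'eel wall}, Calc. Var. Partial Differential Equations 27 (2006), 233--253.

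\bibitem{DKMO} A. DeSimone, R. V. Kohn, S. M\"uller, and F. Otto, \emph{Repulsive interaction of N\'eel walls, and the internal length scale of the cross-tie wall}, Multiscale Model. Simul. 1 (2003), 57--104.

\bibitem{Don} M. J. Donahue, \emph{Micromagnetic investigation of periodic cross-tie/vortex wall geometry}, Adv. Condens. Matter Phys. (2012).

\bibitem{HS} A. Hubert and R. Sch\"afer, \emph{Magnetic Domains}, Springer, Berlin, 1998.

\bibitem{IM} R. Ignat and R. Moser, \emph{Interaction energy of domain walls in a nonlocal Ginzburg--Landau type model from micromagnetics}, Arch. Ration. Mech. Anal. 221 (2016), 419--485.

\bibitem{IM2} R. Ignat and R. Moser, \emph{Separation of domain walls with nonlocal interaction and their renormalised energy by $\Gamma$-convergence in thin ferromagnetic films}, arXiv:2007.05327.

\bibitem{IO} R. Ignat and F. Otto, \emph{A compactness result in thin-film micromagnetics and the optimality of the N\'eel wall}, J. Eur. Math. Soc. 10 (2008), 909--956.

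\bibitem{IO2} R. Ignat and F. Otto, \emph{A compactness result for Landau state in thin-film micromagnetics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 247--282.

\bibitem{Met} K. L. Metlov, \emph{A simple analytical description for the cross-tie domain wall structure}, arXiv:cond-mat/0110038.

\bibitem{PdM} J. Palis and W. de Melo, \emph{Geometric Theory of Dynamical Systems}, Springer, New York, 1982.

\bibitem{SzN} B. Sz.-Nagy, \emph{\"Uber Parallelmengen nichtkonvexer ebener Bereiche}, Acta Sci. Math. (Szeged) 20 (1959), 36--47.

\bibitem{Wie} N. Wiese, S. McVitie, J. N. Chapman, A. Capella-Kort, and F. Otto, \emph{On the scaling behaviour of cross-tie domain wall structures in patterned NiFe elements}, EPL 80 (2007), 57003.

\end{thebibliography}

\end{document}
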